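# Ihara's identity for all split groups and all Langlands L-functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a split semisimple group over a non-archimedean local field, $\Gamma$ a torsion-free cocompact lattice, and $V$ any representation of the dual group. We prove that the unramified L-function of $L^2(\Gamma\backslash G)$ attached to $V$ is an Euler-characteristic factor times a finite product, with integer exponents, of zeta functions of closed geodesics in the quotient of the building. The shape of the identity depends only on the root datum and on $V$. We compute the contribution of each slope in closed form. We obtain fully explicit identities for the standard L-functions of classical groups of every rank, and for all L-functions in rank two, including $G_2$.

## 1. Introduction

### 1.1. The problem and previous results

Let $F$ be a non-archimedean local field with residue cardinality $q$. Let $G$ be the group of $F$-points of a split connected semisimple group, and $K$ its standard hyperspecial subgroup. Let $\Gamma\subset G$ be discrete, torsion-free and cocompact, and put $N_\Gamma=|\Gamma\backslash G/K|$. For a finite-dimensional algebraic representation $V$ of the dual group, put
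$$L(\Gamma,V,u)=\prod_\pi\det\bigl(1-u\,V(s_\pi)\bigr)^{-1}.$$
Here $\pi$ runs, with multiplicity, over the unramified constituents of $L^2(\Gamma\backslash G)$, and $s_\pi$ is the Satake parameter.

For $\mathrm{PGL}_2$ and the standard representation, Ihara [Ih] proved
$$L(\Gamma,V,q^{1/2}u)=(1-u^2)^{-\chi}Z(u),$$
where $Z$ counts closed geodesics in the quotient graph and $\chi$ is its Euler characteristic. Hashimoto [Ha] and Bass [Ba1] completed the rank one theory.

Deitmar [De] defined geometric zeta functions in higher rank and proved their rationality, using Jacquet modules and Euler–Poincaré functions; see also [DK]. The search for the higher rank form of Ihara's identity began with Deitmar and Hoffman [DH]. Such identities have been proved in the following cases.

| Group | Representation | Authors |
|---|---|---|
| $\mathrm{PGL}_3$ | standard | Kang–Li [KL], Kang–Li–Wang [KLW1] |
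| $\mathrm{PGSp}_4$ | degree 4 | Fang–Li–Wang [FLW] |
| $\mathrm{PGSp}_4$ | degree 5 | Kang–Li–Wang [KLW2] |
| $\mathrm{PGL}_n$, also over division algebras | standard | Kang–Yu [KY] (2026) |

Kang and Wang [KW] extended the $\mathrm{PGL}_3$ identity to abstract complexes of type $\widetilde A_2$. To my knowledge, no identity for an L-function was known for an exceptional group, or for any simple group of rank at least three outside type $A$. We treat all split $G$ and all $V$.

### 1.2. Geodesic zeta functions

Let $X$ be the cocharacter lattice and $\mathfrak a=X\otimes\mathbb R$. Let $R\supset R^+\supset\Delta$ be the roots, positive roots and simple roots, and $\rho$ the half sum of $R^+$. Fix a rational inner product on $\mathfrak a$ invariant under the Weyl group $W$.

The group $\widetilde W=X\rtimes W$ acts on $\mathfrak a$, and $t_\lambda$ denotes translation by $\lambda$. The walls are the hyperplanes $\alpha=n$ with $\alpha\in R$, $n\in\mathbb Z$. The base alcove is $C=\{0<\alpha<1 \text{ for all }\alpha\in R^+\}$. The length $\ell(w)$ is the number of walls separating $C$ from $wC$.

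Let $\mathcal I$ be the Iwahori subgroup. We call the elements of $G/\mathcal I$ *chambers*. Two chambers have a relative position $\delta(c,c')\in\widetilde W$. The Iwahori–Hecke algebra $H$ acts on the space $M_\Gamma$ of functions on $\Gamma\backslash G/\mathcal I$ by
$$(T_wm)(c)=\sum_{\delta(c,c')=w}m(c').$$

A **geodesic type** is a pair $(D,x)$, where $D\subset\widetilde W$ is a finite subgroup normalized by $x\in\widetilde W$, such that for some $p\in\overline C$ and $0\ne v\in\mathfrak a$:

1. $D$ fixes the line $p+\mathbb Rv$ pointwise and contains the reflections in all walls through $p$;
2. $x$ translates this line by $v$, and no wall through $p$ separates $C$ from $xC$.

Counting walls gives
$$\ell(dx^n)=\ell(x^nd)=\ell(d)+n\ell(x)\qquad(d\in D,\ n\ge0).\tag{1}$$
Also, $K_D=\mathcal ID\mathcal I$ is a compact open subgroup, and the $T_d$ with $d\in D$ span a subalgebra $H_D$.

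A *cell* is a coset $f=gK_D$, viewed as a finite set of chambers. Geometrically it is the facet containing $gp$, with a finite amount of marking. Write $gK_D\to g'K_D$ if $g^{-1}g'\in K_DxK_D$. By (1), along a path $f_0\to f_1\to\cdots$ the points $g_np$ are equally spaced on a geodesic of the building. A **closed geodesic** of type $(D,x)$ is a cycle in the finite directed graph $\Gamma\backslash G/K_D$.

If $f\to f'$, then by (1) the relation $\delta(c,c')=x$ is a bijection $j:f\to f'$. This is parallel transport. A **twist** is a finite-dimensional $H_D$-module $E$ with an operator $x_E$ of finite order such that $x_ET_d=T_{xdx^{-1}}x_E$. It gives fibres $\mathrm{Hom}_{H_D}(E,\mathbb C^f)$ and transport maps $a\mapsto j^*a\,x_E^{-1}$. So each closed geodesic $\gamma$ has a holonomy of finite order. Put
$$Z(D,x,E;u)=\prod_{\gamma\ \mathrm{primitive}}\det\bigl(1-u^{|\gamma|}\,\mathrm{hol}_E(\gamma)\bigr)^{-1}.$$
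The trivial twist, $T_d\mapsto q^{\ell(d)}$ and $x_E=1$, gives the *untwisted* zeta function $\prod_\gamma(1-u^{|\gamma|})^{-1}$.

The group $\Gamma$ acts freely on cells. The usual determinant formula for a finite directed graph therefore gives
$$Z(D,x,E;u)=\det\bigl(1-uU\mid \mathrm{Hom}_{H_D}(E,M_\Gamma)\bigr)^{-1},\qquad Ua=T_x\,a\,x_E^{-1}.\tag{2}$$

### 1.3. Results

Weights of $V$ are always counted with multiplicity.

**Theorem A.** *Fix the root datum and $V$. There are finitely many geodesic types $(D_j,x_j)$, twists $E_j$, roots of unity $\zeta_j$, rationals $a_j$, and integers $m_j\ge1$ and $n_j$, such that for every $F$ and every $\Gamma$*
$$L(\Gamma,V,u)=Z_0(u)\prod_jZ\bigl(D_j,x_j,E_j;\ \zeta_jq^{a_j}u^{m_j}\bigr)^{n_j}.\tag{3}$$
*Each $E_j$ is the $q$-deformation of a fixed representation of a finite group. The factor $Z_0$ is a finite product of terms $1-\zeta q^au$, with integer exponents proportional to $N_\Gamma$. It is given by*
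$$\log Z_0(u)=N_\Gamma\sum_{r\ge1}\frac{u^r}{r}\sum_{\mu\ \text{weight of }V}[e^{r\mu}]\prod_{\alpha\in R^+}\frac{1-e^{\alpha^\vee}}{1-q^{-1}e^{\alpha^\vee}}.\tag{4}$$

Here $[e^{r\mu}]$ denotes a coefficient in the power series expansion. Since $N_\Gamma$ is proportional to the Euler characteristic of $\Gamma$, the factor $Z_0$ is the analogue of $(1-u^2)^{-\chi}$.

The list in (3) comes from a noetherian induction and is not unique. The next theorem makes the identity canonical. The **slope** of the $j$-th factor is the dominant $W$-conjugate of $v_j/m_j$, where $v_j$ is the translation vector of $(D_j,x_j)$. We assign slope $0$ to $Z_0$.

Let $\theta_\mu\in H$ be the Bernstein elements. For $I\subset\Delta$, let $\varepsilon_I$ be the idempotent proportional to $\sum_{w\in W_I}T_w$. For dominant $\nu$, put $J(\nu)=\{\alpha\in\Delta:\alpha(\nu)=0\}$. For $I\subset J=J(\nu)$, let $\Xi(\nu,I)$ be the multiset of weights of $V$ of the form
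$$\nu+\sum_{\alpha\in J}c_\alpha\alpha^\vee\qquad\text{with } c_\alpha>0\text{ for all }\alpha\in J\smallsetminus I.$$

**Theorem B.** *In the identity (3) constructed below, the product of the factors of slope $\nu$ is*
$$Z_\nu(u)=\prod_{I\subset J(\nu)}\det\Bigl(\prod_{\mu\in\Xi(\nu,I)}(1-u\theta_\mu)\ \Big|\ \varepsilon_IM_\Gamma\Bigr)^{-(-1)^{|J(\nu)\smallsetminus I|}}.$$

In many cases no twists are needed and every factor can be written down.

**Theorem C.** *Let $G$ be adjoint. If $G$ is classical and $V$ is the standard representation, or if $G$ has rank two and $V$ is arbitrary, then $L(\Gamma,V,u)/Z_0(u)$ is the explicit alternating product of untwisted zeta functions given in §7.*

For example, for the standard representation in types $B_n$ and $C_n$,
$$\frac{L(\Gamma,V,q^{\rho(e_1)}u)}{Z_0(q^{\rho(e_1)}u)}=\prod_{k=1}^n\ \prod_{A}Z_{k,A}\bigl(\mathrm{sgn}_A\,u^{n_A}\bigr)^{(-1)^{|A|-1}}.\tag{5}$$
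Here $A$ runs over the nonempty subsets of $\mathbb Z/k$ up to rotation, and $n_A$ is the least period of $A$. The number $\mathrm{sgn}_A$ is the sign of rotation by $n_A$ as a permutation of $A$. The function $Z_{k,A}$ counts closed geodesics of direction $e_1+\dots+e_k$ and transversal position $A$. The identity for $G_2$ is (9).

### 1.4. Method and credits

The L-function is the determinant of an endomorphism of a projective $H$-module, whose eigenvalues are monomials in the Satake parameter. We show that the Grothendieck group of all such endomorphisms is generated by scalars and by the operators $U$ of (2). This needs no classification of representations.

Several ideas come from elsewhere.

- Geodesic types are modelled on the straight elements of He and Nie [HN]. The grouping by slope is a multiplicative form of the Newton decomposition of the cocenter [CH].
- The formula in Theorem B is modelled on Clozel's compact traces [Cl].
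- Lemma 1 is a case of Lusztig's reduction theorem [Lu2]. The shortest-vector argument in §4 imitates Kempf's optimal cocharacters.
- Proposition 2 is a Hecke algebra analogue of Moody's induction theorem. For $p$-adic groups it is due to Dat [Da] rationally and to Bartels and Lück [BL] integrally. We prove the version we need directly, by truncating the Schneider–Stuhler type resolution of [OS].
- Section 7 uses Euler–Poincaré complexes on Levi subgroups, as in [De] and in Drinfeld's computation of orbital integrals on $\mathrm{GL}_n$.

## 2. Affine Hecke algebras

In §§2–4 the root datum need not be semisimple. The coefficient field $\Bbbk$ is either $\mathbb C$, with $q>1$ real, or an algebraic closure of $\mathbb C(q)$, with compatible powers $q^a$. In both cases finite Hecke algebras, and their crossed products with finite groups, are semisimple. Put
$$\overline T_w=q^{-\ell(w)/2}T_w,\qquad \Lambda=\{\zeta q^a:\ \zeta\text{ a root of unity},\ a\in\mathbb Q\}.$$
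We use the following standard facts; see [Lu2], [Gö], [CH].

**(H1)** There is an embedding $\Bbbk[X]\to H$, $\lambda\mapsto\theta_\lambda$, with $\theta_\lambda=\overline T_{t_\lambda}$ for dominant $\lambda$. For every $\lambda$, the difference $\theta_\lambda-\overline T_{t_\lambda}$ is a combination of shorter $T_w$. We have $H=\bigoplus_{w\in W}T_w\Bbbk[X]$, with centre $\mathfrak Z=\Bbbk[X]^W$. For $\alpha\in\Delta$ there is $\iota_\alpha\in H$ with
$$\iota_\alpha\theta_\lambda=\theta_{s_\alpha\lambda}\iota_\alpha,\qquad\iota_\alpha^2=(q-\theta_{\alpha^\vee})(q-\theta_{-\alpha^\vee}).$$

**(H2)** For $J\subset\Delta$, the subalgebra $H(J)=\bigoplus_{w\in W_J}T_w\Bbbk[X]$ is the Hecke algebra of $(X,R_J)$. It has centre $\mathfrak Z(J)=\Bbbk[X]^{W_J}$. It has its own alcove $C_J\supset C$, length $\ell_J$, and basis $T^J_w$ indexed by $\widetilde W_J=X\rtimes W_J$. We have
$$H(J)=H(J)^{\mathrm{aff}}\rtimes\Omega_J,$$
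where the first factor is the Hecke algebra of the Coxeter group $\mathbb ZR_J^\vee\rtimes W_J$, and $\Omega_J\cong X/\mathbb ZR_J^\vee$ is the stabilizer of $C_J$.

If $w\in t_\lambda W_J$ and $\alpha(\lambda)\ge0$ for all $\alpha\in R^+\smallsetminus R_J$, then $\overline T{}^J_w=\overline T_w$. Indeed this holds for dominant translations, and multiplying such a $w$ on either side by a simple reflection of $W_J$ changes $\ell$ and $\ell_J$ equally.

**(H3)** Write $\mathrm{Ind}_J=H\otimes_{H(J)}(-)$. For an $H(Q)$-module $\sigma$, the restriction of $\mathrm{Ind}_Q\sigma$ to $H(I)$ has a filtration with quotients $H(I)\otimes_{H(I\cap wQ)}{}^w\sigma$. Here $w$ runs over the minimal representatives of $W_I\backslash W/W_Q$. In particular, for finite-dimensional $\sigma$, the $\Bbbk[X]$-weights of $\mathrm{Ind}_Q\sigma$ are the $wt$, where $t$ is a weight of $\sigma$ and $w$ is minimal in $wW_Q$.

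Let $\bar\kappa\supset\Bbbk$ be an algebraically closed field. Then $\bar\kappa^\times/\Lambda$ is a $\mathbb Q$-vector space, and we write $\bar c$ for the class of $c$. A character $t:X\to\bar\kappa^\times$ induces a linear map $\bar t:X_{\mathbb Q}\to\bar\kappa^\times/\Lambda$.

**Lemma 1.** *Suppose $t(\alpha^\vee)\notin\Lambda$ for all $\alpha\in R\smallsetminus R_J$. Let $N$ be a finite-dimensional $H\otimes\bar\kappa$-module with weights in $Wt$. Let $N'$ be the sum of its generalized weight spaces for the weights in $W_Jt$. Then $\mathrm{Ind}_JN'\to N$ is an isomorphism.*

*Proof.* The space $N'$ is a generalized eigenspace of $\mathfrak Z(J)$, so it is $H(J)$-stable.

An element of $W$ fixing $t$ fixes $(\ker\bar t)^\perp$ pointwise. It is therefore a product of reflections $s_\alpha$ with $\alpha^\vee\in\ker\bar t$, and lies in $W_J$. By (H3), the kernel and cokernel of our map have no weights in $W_Jt$.

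Any of their weights has the form $wt'$, with $t'\in W_Jt$ and $w$ minimal in $wW_J$. The positive roots made negative by $w$ lie outside $R_J$. So the elements $\iota_\alpha$ along a reduced word for $w$ identify the generalized weight spaces of $t'$ and $wt'$. Hence the kernel and cokernel vanish. ∎

## 3. Finite resolutions

In this section $H$ is the Hecke algebra of the Coxeter group $\mathbb ZR^\vee\rtimes W$, acting on $\operatorname{span}R^\vee$. For a relatively open face $A$ of the closed alcove, let $W_A$ be its stabilizer and put $H_A=H_{W_A}$.

**Proposition 2.** *Let a finitely generated abelian group $\Omega'$ act by isometries preserving the alcove, and hence on $H$. Then every finitely generated $H\rtimes\Omega'$-module has a finite resolution by finitely generated projectives. The Grothendieck group of these modules is generated by modules induced from finite-dimensional modules of algebras $H_A\rtimes\Phi$, where $\Phi\subset\Omega'$ is a finite subgroup stabilizing $A$.*

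*Proof.* Call a ring regular if it is left noetherian and has the stated resolution property. Farrell and Hsiang [FH] proved that a twisted Laurent extension of a regular ring is regular, and that induction to it is surjective on $K_0$. So we may assume that $\Omega'$ is finite.

Let $H^{\le n}$ be the span of the $T_w$ with $\ell(w)\le n$.

*Step 1: $\bigoplus_nH^{\le n}$ is a finite module over a finitely generated graded central subalgebra $\widetilde{\mathfrak Z}$.*

In $\operatorname{gr}H$, the product $T_wT_{w'}$ is $T_{ww'}$ if lengths add, and is $0$ otherwise. So the $T_{t_\lambda}$ span a commutative subalgebra $S$ on which $W$ acts.

Choose a nonzero $\eta_i\in\mathbb ZR^\vee$ on each edge of each Weyl chamber. For $w\in W$ we have
$$\ell(t_\lambda w)=\sum_{\alpha>0}|\alpha(\lambda)-\delta_\alpha|,$$
where $\delta_\alpha\in\{0,1\}$ depends only on $w$. Write $\lambda=\sum a_i\eta_i$ in a closed chamber containing it. If $a_i\ge2$, the formula gives $\ell(t_\lambda w)=\ell(t_{\eta_i})+\ell(t_{\lambda-\eta_i}w)$. Hence $S$ is finitely generated and $\operatorname{gr}H$ is finite over $S$. By Noether's theorem, $\operatorname{gr}H$ is finite over the finitely generated algebra $S^W$.

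By (H1), homogeneous generators of $S^W$ are leading terms of central elements of $H$. These elements, together with $1\in H^{\le1}$, generate a suitable $\widetilde{\mathfrak Z}$.

*Step 2: a noetherian ring.* For faces $A,B$ and $n\ge0$, put
$$\mathcal R_n(A,B)=\{h\in H:\ hH_B\subset H_AH^{\le n}\},$$
and put $\mathcal R_n=0$ for $n<0$. Then
$$\mathcal R_n(A,B)\,\mathcal R_{n'}(B,B')\subset\mathcal R_{n+n'}(A,B').$$
So $\mathcal R=\bigoplus_{n,A,B}\mathcal R_n(A,B)$ is a ring under matrix multiplication, containing $\widetilde{\mathfrak Z}$ diagonally in its centre. We have $\mathcal R_n(A,B)\subset H^{\le n+c}$ for a constant $c$. By Step 1, $\mathcal R$ is finite over $\widetilde{\mathfrak Z}$, and hence noetherian.

*Step 3: a basis of $\mathcal R_n(A,B)$.* By a half-space we mean an open half-space bounded by a wall. Let $\Sigma_n(B)$ be the set of points that lie in at most $n$ half-spaces not containing $B$. It is a finite subcomplex of the apartment. For $n\ge0$ it is star-shaped about each point of $B$, and hence contractible. We claim that
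$$\mathcal R_n(A,B)=\operatorname{span}\{T_w:\ w^{-1}A\subset\Sigma_n(B)\}.\tag{6}$$

Put $\ell_A(w)=\min\ell(W_Aw)$. Then $H_AH^{\le n}$ is spanned by the $T_w$ with $\ell_A(w)\le n$. For $b\in W_B$, the number $\ell_A(wb)$ counts the half-spaces containing $w^{-1}A$ but not $bC$. It is at most the number containing $w^{-1}A$ but not $B$.

Equality holds for some $b$. To see this, take $p\in B$ and a generic point $p'$ near $w^{-1}A$, and let $bC$ contain $p-\epsilon(p'-p)$ for small $\epsilon>0$. Thus $w^{-1}A\subset\Sigma_n(B)$ if and only if $\ell_A\le n$ on $wW_B$. This proves $\supset$ in (6).

Conversely, let $h\in\mathcal R_n(A,B)$ have a nonzero component in $T_wH_B$. Take a longest term of that component, and multiply $h$ on the right by the $T_b$ that completes it to the longest element $w_1$ of $wW_B$. The product has nonzero coefficient at $T_{w_1}$, so $\ell_A(w_1)\le n$. Since $\ell_A$ is monotone for the Bruhat order, $\ell_A\le n$ on $wW_B$. This proves (6).

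*Step 4: the truncated complex.* A *filtration* of an $H$-module $N$ is a family of subspaces $N_A(n)$, $n\in\mathbb Z$, such that

- $\mathcal R_j(A,B)N_B(n)\subset N_A(n+j)$;
- $\bigcup_nN_A(n)=N$ for each $A$;
- $\bigoplus_{A,n}N_A(n)$ is finitely generated over $\mathcal R$.

Then $N_A(n)$ is $H_A$-stable, and $N_A(n)\subset N_{A'}(n)$ whenever $A'$ is a face of $A$. The cellular boundary of the alcove therefore defines a complex
$$\mathcal K_n(N):\quad\cdots\to\bigoplus_{\dim A=1}H\otimes_{H_A}N_A(n)\to\bigoplus_{\dim A=0}H\otimes_{H_A}N_A(n)\to N\to0 .$$
We claim that it is exact for large $n$.

First take the *free* case, $N=H$ and $N_A(n)=\mathcal R_{n-a}(A,B)$ for fixed $a$ and $B$. The element $T_w^{-1}\otimes T_w\in H\otimes_{H_A}H$ depends only on the facet $w^{-1}A$. By (6), these elements identify $\mathcal K_n(N)$ with $H$ tensored with the augmented chain complex of $\Sigma_{n-a}(B)$. This is exact for $n\ge a$.

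In general, choose homogeneous generators over $\mathcal R$. They give a surjection $P\to N$ from a finite sum of free filtered modules, surjective on every piece. By Step 2, the subspaces induced on the kernel $N^{(1)}$ form a filtration. Since $H$ is free over $H_A$, the sequence
$$0\to\mathcal K_n(N^{(1)})\to\mathcal K_n(P)\to\mathcal K_n(N)\to0$$
is exact. For large $n$, the homology of $\mathcal K_n(N)$ in degree $j$ is thus that of $\mathcal K_n(N^{(1)})$ in degree $j-1$. All these complexes lie in degrees $-1,\dots,|\Delta|$. Repeating the argument $|\Delta|+2$ times proves the claim.

*Step 5.* Let $N$ be a finitely generated $H\rtimes\Omega'$-module. Choose a finite-dimensional $\Omega'$-stable generating subspace $N_0$, and put $N_A(n)=H_AH^{\le n}N_0$. This is a filtration, and $\mathcal K_n(N)$ is $\Omega'$-equivariant.

For large $n$ it is a resolution of $N$. Its terms are sums of modules induced from the finite-dimensional $H_A\rtimes\mathrm{Stab}_{\Omega'}(A)$-modules $N_A(n)$, twisted by the orientation character of $A$. These are projective, by semisimplicity. ∎

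## 4. Monomial endomorphisms

We return to an arbitrary root datum. Let $\mathcal C(H)$ be the category of finitely generated $H$-modules with an endomorphism $\varphi$ that is killed by a product of central polynomials
$$\prod_{\mu\in W\lambda}(\varphi^d-c\,\theta_\mu),\qquad d\ge1,\ c\in\Lambda,\ \lambda\in X.$$
It is abelian, and $\mathrm{Ind}_J:\mathcal C(H(J))\to\mathcal C(H)$ is exact. Let $\mathcal G(H)$ be its Grothendieck group.

Let $\nu\in X_{\mathbb Q}$ be dominant and put $J=J(\nu)$. Consider the following data:

- a point $p\in\overline C_J$, and a finite group $D\subset\widetilde W_J$ that fixes $p$ and contains the reflections in all walls of $R_J$ through $p$;
- an integer $m\ge1$, and $x\in\Omega_J$ normalizing $D$ with $xp=p+m\nu$;
- a finite-dimensional $H(J)_D$-module $E$, with an operator $x_E$ as in the definition of a twist;
- a scalar $b\in\Lambda$.

They define a **standard module of slope $\nu$**,
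$$B=\bigl(H(J)\otimes_{H(J)_D}E\bigr)^{\oplus m}.$$
The endomorphism $\varphi$ permutes the summands cyclically, with
$$\varphi^m(h\otimes e)=b\,hT^J_x\otimes x_E^{-1}e.$$
The module $B$ is projective over $H(J)$. Some power of $x$ is a translation, so
$$\varphi^d=c\,\theta_{d\nu}\ \text{ on }B,\qquad\text{for some }d\ge1\text{ and }c\in\Lambda.\tag{7}$$

**Theorem 3.** *The group $\mathcal G(H)$ is generated by the classes of $\mathrm{Ind}_{J(\nu)}B$, with $B$ standard of slope $\nu$. For $\nu=0$ one may take $m=1$, $x=1$ and $x_E=1$.*

*Proof. Step 1: reduction to modules satisfying (7).* Let $N$ be killed by a product $\Pi$ of the above polynomials, and put $\mathcal A=\mathfrak Z[\varphi]/(\Pi)$. Then $N$ is a finite $\mathcal A$-module. We use noetherian induction on its support.

By filtering $N$, we may assume that a prime $\mathfrak p$ of $\mathcal A$ kills $N$ and that $N$ is torsion-free over $\mathcal A/\mathfrak p$. Let $\kappa$ be the fraction field of $\mathcal A/\mathfrak p$, and let $\varphi_0\in\kappa^\times$ be the image of $\varphi$.

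Extend $\mathfrak Z\to\kappa$ to a character $t:\Bbbk[X]\to\bar\kappa$. The possible extensions form one $W$-orbit. Since $\Pi(\varphi_0)=0$, the affine subspace
$$\mathfrak A=\{\xi\in X_{\mathbb Q}:\ \bar t(\xi)=\bar\varphi_0\}$$
is nonempty. Let $\nu$ be its unique shortest vector. After replacing $t$ by a conjugate, $\nu$ is dominant. Put $J=J(\nu)$. This choice has two consequences.

- If $t(\alpha^\vee)\in\Lambda$, then $\alpha^\vee$ is parallel to $\mathfrak A$, hence orthogonal to $\nu$. So $\alpha\in R_J$.
- For $\gamma\in\mathrm{Gal}(\bar\kappa/\kappa)$, write $\gamma\circ t=t\circ w$ with $w\in W$. Since $\gamma$ fixes $\varphi_0$ and $\Lambda$, we have $w\mathfrak A=\mathfrak A$. So $w\nu=\nu$ and $w\in W_J$. It follows that $t(\mathfrak Z(J))\subset\kappa$.

Let $N'\subset N\otimes_{\mathcal A}\kappa$ be the generalized eigenspace of $\mathfrak Z(J)$ for the character $t$. Put $B=N\cap N'$. It is stable under $H(J)$ and $\varphi$, and is finite over $\mathfrak Z$. By Lemma 1, the map $\mathrm{Ind}_JB\to N$ becomes an isomorphism over $\kappa$. Its kernel and cokernel have smaller support, so they are covered by the induction.

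Choose $d$ with $d\nu\in X$ and $\varphi_0^d=c\,t(d\nu)$ for some $c\in\Lambda$. Then $\varphi^d-c\theta_{d\nu}$ is nilpotent on $B$. After filtering $B$, we may assume (7). If $\nu=0$, we split $B$ into eigenspaces of $\varphi$ and take $d=1$.

*Step 2: modules satisfying (7).* Choose $b_0\in\Lambda$ with $b_0^d=c$, and put $\psi=\varphi/b_0$. A finitely generated $H(J)$-module satisfying (7) is the same as a finitely generated module over $H(J)^{\mathrm{aff}}\rtimes\Omega'$, where
$$\Omega'=(\Omega_J\times\langle\psi\rangle)/(\psi^d=t_{d\nu})$$
and $\psi$ is central. By Proposition 2, we may assume that $B$ is induced from a finite-dimensional $H(J)_A\rtimes\Phi$-module $E$.

The image of $\Phi$ in $\Omega'/\Omega_J\cong\mathbb Z/d$ is generated by $\psi^m$ for some $m\mid d$. Choose $y=x\psi^{-m}\in\Phi$ with $x\in\Omega_J$, taking $y=1$ if $m=d$. Put $D=W_A\rtimes(\Phi\cap\Omega_J)$, and let $x_E$ be the action of $y$ on $E$.

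Let $\psi$ act on $\mathfrak a$ as translation by $\nu$. The finite group $\Phi$ acts on $\mathfrak a/\operatorname{span}R_J^\vee$ by translations, hence trivially. So it fixes the barycentre $p$ of $A$. Thus $D$ fixes $p$, and $xp=p+m\nu$. Finally,
$$B=\bigoplus_{i=0}^{m-1}\psi^i\bigl(H(J)\otimes_{H(J)_D}E\bigr),\qquad\psi^m(h\otimes e)=hT^J_x\otimes y^{-1}e.$$
So $B$ is standard, with $b=b_0^m$. ∎

We now identify the standard modules with geodesic flows.

**Lemma 4.** *Let $B$ be standard of slope $\nu\ne0$. There is $z\in\widetilde W$ such that $(D',x')=(z^{-1}Dz,\,z^{-1}xz)$ is a geodesic type, and $\mathrm{Ind}_JB\cong(H\otimes_{H_{D'}}E)^{\oplus m}$ with*
$$\varphi^m(h\otimes e)=b\,q^{-m\rho(\nu)}\,hT_{x'}\otimes x_E^{-1}e .$$

*Proof.* Call a wall *transversal* if its root is not in $R_J$. Move $p$ in the direction $\nu$ so that it lies on no transversal wall. Choose an alcove $zC\subset C_J$ whose closure contains $p$. Then $(D',x')$ is a geodesic type, with line $z^{-1}(p+\mathbb R\nu)$. Since $x^n=t_{nm\nu}$ for some $n\ge1$, (1) gives $\ell(x')=2m\rho(\nu)$.

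For $a,a'\in\widetilde W$, put $T(a,a')=\overline T_{a^{-1}a'}$. Orient the walls by the positive roots. Write $a\preceq a'$ if every transversal wall separating $aC$ from $a'C$ has $aC$ on its negative side. This relation is transitive and invariant under left multiplication by $\widetilde W_J$.

Suppose $a\preceq a'\preceq a''$, and one of the two steps crosses only transversal walls. Then no wall is crossed twice, so $T(a,a')T(a',a'')=T(a,a'')$.

Let $\eta\in X$ be a positive multiple of $\nu$, and put $a_n=t_{-n\eta}$. Fix $n$ with $a_n\preceq z$, and let $g=T(a_n,z)$, an invertible element of $H$. Take $w\in\widetilde W_J$ with $z\preceq wz$. For large $r$ there are two chains
$$a_{n+r}\preceq a_n\preceq z\preceq wz,\qquad a_{n+r}\preceq wa_n\preceq wz .$$
Computing $T(a_{n+r},wz)$ along both, and using (H2), gives
$$\theta_{r\eta}\,g\,\overline T_{z^{-1}wz}=\overline T_{t_{r\eta}w}\,g=\theta_{r\eta}\,\overline T{}^J_w\,g.$$
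Thus $\overline T{}^J_w\,g=g\,\overline T_{z^{-1}wz}$. This applies to all $w\in D$ and to $w=x$. So $h\otimes e\mapsto hg\otimes e$ is the required isomorphism. ∎

## 5. Proof of Theorem A

Let $\Bbbk=\mathbb C$. For $N\in\mathcal C(H)$ and a finite-dimensional $H$-module $M$, put
$$\operatorname{div}(N,M)=\sum_i(-1)^i\bigl(\text{eigenvalues of }\varphi\text{ on }\mathrm{Ext}^i_H(N,M)\bigr)\in\mathbb Z[\mathbb C^\times].$$
The sum is finite by Proposition 2. It is additive in both variables, and
$$\operatorname{div}(\mathrm{Ind}_JB,M)=\operatorname{div}(B,M|_{H(J)}).$$
If $\operatorname{div}(N,M)=\sum n_c[c]$, put $\zeta(N,M)=\prod_c(1-cu)^{-n_c}$.

For $I\subset\Delta$ and a finite $W_I$-stable multiset $\Xi\subset X$, define
$$P_I(\Xi)=H\varepsilon_I[\varphi]\Big/\Bigl(\prod_{\mu\in\Xi}(\varphi-\theta_\mu)\Bigr)\in\mathcal C(H),$$
where $\mathfrak Z(I)$ acts on $H\varepsilon_I$ by right multiplication. This module is projective, and $\varphi$ is a companion matrix. Hence
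$$\zeta(P_I(\Xi),M)=\det\Bigl(\prod_{\mu\in\Xi}(1-u\theta_\mu)\ \Big|\ \varepsilon_IM\Bigr)^{-1}.$$
Let $P=P_\Delta(\text{weights of }V)$. The map $\mathfrak Z\to\varepsilon_\Delta H\varepsilon_\Delta$ is inverse to the Satake isomorphism, so $\zeta(P,M_\Gamma)=L(\Gamma,V,u)$.

**The product formula.** Theorem 3 gives
$$[P]=\sum_jn_j[\mathrm{Ind}\,B_j]\quad\text{in }\mathcal G(H).\tag{8}$$
If $B_j$ has slope $\nu\neq0$, then Lemma 4 and (2) give
$$\zeta(\mathrm{Ind}\,B_j,M_\Gamma)=Z\bigl(D',x',E;\ b\,q^{-m\rho(\nu)}u^m\bigr).$$
This proves (3) for the given $q$, with $Z_0$ the contribution of the terms of slope $0$.

**The factor $Z_0$.** A term of slope $0$ is a sum of modules $H\varepsilon$, with $\varepsilon\in H_D$ an idempotent and $\varphi=b$ a scalar. Let $\tau:H\to\mathbb C$ be the trace given by the coefficient of $T_1$. Since $\Gamma$ acts freely on $G/K_D$, each $T_d$ with $1\ne d\in D$ has trace $0$ on $M_\Gamma$. Thus
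$$\dim\varepsilon M_\Gamma=\tau(\varepsilon)\dim M_\Gamma=N_\Gamma\,\tau(\varepsilon)/\tau(\varepsilon_\Delta).$$
The module $H\varepsilon$ contributes $(1-bu)^{-\dim\varepsilon M_\Gamma}$, so $Z_0$ has the stated form.

For $r\ge1$, apply $\tau$ to the Hattori–Stallings trace of $\varphi^r$. By Proposition 2 and [Ba2], this is an additive function on $\mathcal C(H)$. It vanishes on the terms of nonzero slope. Indeed, by Lemma 4 their trace is $0$ if $m\nmid r$. Otherwise it is represented by an element of $H_{D'}T_{x'}^{r/m}$, which $\tau$ kills by (1). So (8) gives
$$\log Z_0(u)=N_\Gamma\sum_{r\ge1}\frac{u^r}r\cdot\frac{\tau\bigl(\varepsilon_\Delta\sum_\mu\theta_{r\mu}\bigr)}{\tau(\varepsilon_\Delta)}.$$

Put
$$\mathbf c=\prod_{\alpha>0}\frac{1-q^{-1}e^{-\alpha^\vee}}{1-e^{-\alpha^\vee}}.$$
By Macdonald's Plancherel formula [Ma], for $z\in\mathfrak Z$ the ratio $\tau(z\varepsilon_\Delta)/\tau(\varepsilon_\Delta)$ is the integral of $z$ over the compact dual torus against the probability measure proportional to $|\mathbf c|^{-2}$. The function $\sum_{w\in W}w\overline{\mathbf c}$ is a nonzero constant [Ma], and $1/\mathbf c$ has constant term $1$. By symmetrization, the integral is the constant term of $z/\mathbf c$. This proves (4).

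**Independence of $q$.** Apply Theorem 3 over $\Bbbk=\overline{\mathbb C(q)}$ to obtain (8) there.

Lusztig [Lu1] constructed a canonical homomorphism $H_A\to\mathbb C[q^{\pm1/2}][W_A]$ that becomes an isomorphism over $\Bbbk$. Being canonical, it commutes with diagram automorphisms. So each module $E$ in Step 2 of Theorem 3 comes from a complex representation of the finite group $W_A\rtimes\Phi$. All the modules in (8) are therefore defined over $\mathbb C[q^{\pm1/e}]$ for some $e$, after inverting $\sum_{w\in W}q^{\ell(w)}$.

The relation (8) follows from finitely many short exact sequences. After enlarging $e$, these and their annihilating polynomials are defined over a finite extension $\Bbbk_1$ of $\mathbb C(q^{1/e})$. Given a real $q_0>1$, choose a discrete valuation ring $\mathcal O$ of $\Bbbk_1$, with residue field $\mathbb C$, in which $q^{1/e}$ specializes to $q_0^{1/e}$.

Since $\varphi$ satisfies a monic polynomial over $\mathfrak Z_{\mathcal O}$, each object is spanned by an $H_{\mathcal O}[\varphi]$-submodule that is finitely generated over $H_{\mathcal O}$. The class of its reduction does not depend on this lattice, and is additive, by the usual argument for decomposition maps [Se, §15.2]. So (8) specializes to every $q_0$. This completes the proof of Theorem A. ∎

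## 6. Proof of Theorem B

In the next two lemmas $\Bbbk=\mathbb C$ and the root datum is arbitrary. Call $\beta\in\mathcal G(H(J))$ *null* if $\operatorname{div}(\beta,\sigma)=0$ for all finite-dimensional $H(J)$-modules $\sigma$.

**Lemma 5.** *Let $N=\sum_\nu\mathrm{Ind}\,\beta_\nu$, where $\beta_\nu$ is an integer combination of standard modules of slope $\nu$. Let $\nu_0\in X_{\mathbb Q}$ be $W$-invariant. Suppose that for every simple $M$ with a weight $t$, every point $c$ of $\operatorname{div}(N,M)$ satisfies $\bar c=\bar t(\nu_0)$. Then $\beta_\nu$ is null for all $\nu\ne\nu_0$. In particular, if $N$ is null, then every $\beta_\nu$ is null.*

*Proof.* By (7), the term $\beta_{\nu_0}$ satisfies the hypothesis, so we may discard it. Suppose some other $\beta_\nu$ is not null, and take such a $\nu$ of maximal norm. Put $J=J(\nu)$. Choose a simple $H(J)$-module $\sigma$ and a point $c_0$ of $\operatorname{div}(\beta_\nu,\sigma)$.

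For $\xi\in\mathfrak a^{W_J}$, let $\sigma_\xi$ be the twist of $\sigma$ by the automorphism that multiplies $T^J_w$ by $\exp(\lambda,\xi)$ for $w\in t_\lambda W_J$. For a standard module of slope $\nu$, this automorphism fixes $H(J)_D$ and multiplies $T_x^J$ by $\exp(m\nu,\xi)$. So $c_0\exp(\nu,\xi)$ is a point of $\operatorname{div}(\beta_\nu,\sigma_\xi)$.

Take $\xi=s\nu+\xi_1$ with $|\xi_1|\le1$, and put $M_\xi=\mathrm{Ind}_J\sigma_\xi$. By (7) and (H3), a point $c$ of $\operatorname{div}(\mathrm{Ind}\,\beta_{\nu'},M_\xi)$ satisfies
$$\log|c|=s(\nu',w\nu)+O(1)\qquad(s\to\infty).$$
Here $w$ is minimal in $wW_J$ and labels the weight from which $c$ arises.

If $\beta_{\nu'}$ is not null, then $|\nu'|\le|\nu|$. So $(\nu',w\nu)<|\nu|^2$ unless $\nu'=\nu$ and $w=1$. That remaining contribution is $\operatorname{div}(\beta_\nu,\sigma_\xi)$. Hence, for large $s$, the point $c_0\exp(\nu,\xi)$ survives in $\operatorname{div}(N,M_\xi)$.

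The hypothesis now forces $\exp(\nu-\nu_0,\xi)$ into a fixed coset of the countable group $\Lambda$, for all $\xi$ in an open subset of $\mathfrak a^{W_J}$. Since $\nu-\nu_0\in\mathfrak a^{W_J}$, we get $\nu=\nu_0$, a contradiction. For the last assertion take $\nu_0=0$. ∎

Let $\nu$ be $W$-invariant, and let $\Xi\subset X\cap(\nu+\operatorname{span}R^\vee)$ be a finite $W$-stable multiset. Let $\Xi_I$ consist of its elements $\nu+\sum c_\alpha\alpha^\vee$ with $c_\alpha>0$ for all $\alpha\in\Delta\smallsetminus I$. Put
$$\beta(\Xi)=\sum_{I\subset\Delta}(-1)^{|\Delta\smallsetminus I|}[P_I(\Xi_I)].$$

**Lemma 6.** *Every point of $\operatorname{div}(\beta(\Xi),\mathrm{Ind}_Q\sigma)$ has the form $t(\mu)$, where $t$ is a weight of $\sigma$ and $\mu\in\Xi\cap(\nu+\operatorname{span}R_Q^\vee)$.*

*Proof.* Consider the Coxeter fan in $\operatorname{span}R$. Let $\mathfrak f_I$ be the open cone spanned by the fundamental weights indexed by $\Delta\smallsetminus I$. Say that $\mu$ is *positive* on a cone if it is positive on all its extremal rays. Then $\Xi_I$ consists of the $\mu\in\Xi$ positive on $\mathfrak f_I$. For $I'\subset Q$, put
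$$\mathfrak c_{I'}=\{\xi\in\operatorname{span}R:\ \xi(\alpha^\vee)=0\text{ for }\alpha\in I',\ \ \xi(\alpha^\vee)>0\text{ for }\alpha\in Q\smallsetminus I'\}.$$

The pairs $(I,w)$ of (H3) with $Q\cap w^{-1}I=I'$ correspond bijectively to the cones $\mathfrak f=w^{-1}\mathfrak f_I$ contained in $\mathfrak c_{I'}$. Also, for $I''\subset I$ and an $H(I'')$-module $\sigma'$, there is an isomorphism of $\mathfrak Z(I)$-modules
$$\varepsilon_I\bigl(H(I)\otimes_{H(I'')}\sigma'\bigr)\cong\varepsilon_{I''}\sigma'.$$
So the divisor equals
$$\sum_{I'\subset Q}\ \sum_t\ \sum_{\mu\in\Xi}n_{I'}(\mu)\,[t(\mu)],\qquad n_{I'}(\mu)=\sum_{\substack{\mathfrak f\subset\mathfrak c_{I'}\\ \mu\text{ positive on }\mathfrak f}}(-1)^{\dim\mathfrak f}.$$
Here $t$ runs over weights of $\sigma$ that represent, with multiplicity, the eigencharacters of $\mathfrak Z(I')$ on $\varepsilon_{I'}\sigma$.

Suppose $\mu-\nu\notin\operatorname{span}R_Q^\vee$. Then $\mu$ is nonzero on the subspace $\mathfrak c_Q$. So $\overline{\mathfrak c}_{I'}\cap\{\mu>0\}$ is nonempty and convex.

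Shrink to zero the coordinates along the rays on which $\mu\le0$. This deformation retracts the convex set onto the union of the nonzero cones in $\overline{\mathfrak c}_{I'}$ on which $\mu$ is positive. The corresponding simplicial complex is therefore contractible, and its reduced Euler characteristic vanishes. This says
$$\sum_{I'\subset I''\subset Q}n_{I''}(\mu)=0\qquad\text{for every }I'\subset Q.$$
Hence all $n_{I'}(\mu)$ vanish. ∎

*Proof of Theorem B.* For dominant $\nu$ and $J=J(\nu)$, let $\beta^\nu\in\mathcal G(H(J))$ be the class $\beta(\Xi(\nu,J))$, formed for the root datum $(X,R_J)$. The right side in Theorem B is $\zeta(\mathrm{Ind}_J\beta^\nu,M_\Gamma)$.

For any $J\subset\Delta$ and $\mu\in\mathfrak a$, write $\mu=\mu_J+\sum_{\alpha\in J}c^J_\alpha\alpha^\vee$ with $\mu_J\in\mathfrak a^{W_J}$. Langlands' combinatorial lemma [Ar, §8] states that
$$\sum_{J\supset I}(-1)^{|J\smallsetminus I|}\ \mathbf 1\bigl[\alpha(\mu_J)>0\ \ \forall\alpha\in\Delta\smallsetminus J\bigr]\ \mathbf 1\bigl[c_\alpha^J>0\ \ \forall\alpha\in J\smallsetminus I\bigr]$$
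is $1$ for $I=\Delta$ and $0$ otherwise. Since $[P_I(\Xi)]$ is additive in $\Xi$, this gives $[P]=\sum_\nu\mathrm{Ind}\,\beta^\nu$.

Let $\sigma$ be a simple $H(J)$-module. For a weight $t$ of $\sigma$, the roots $\alpha\in R_J$ with $t(\alpha^\vee)\in\Lambda$ form a Levi subsystem. After conjugating $t$ by $W_J$, this subsystem is $R_Q$ for some $Q\subset J$. By Lemma 1, $\sigma$ is induced from an $H(Q)$-module with weights in $W_Qt$. By Lemma 6, every point $c$ of $\operatorname{div}(\beta^\nu,\sigma)$ satisfies $\bar c=\bar t(\nu)$.

Now apply Theorem 3 and Lemma 5 to $H(J)$. They show that $\beta^\nu$ differs by a null class from a combination of standard modules of slope $\nu$. The last assertion of Lemma 5, applied to $H$, then shows that the terms of slope $\nu$ in (8) add up to $\beta^\nu$, modulo a null class. ∎

## 7. Explicit identities

Let $G$ be adjoint, let $\nu\ne0$ be dominant, and put $J=J(\nu)$. By Theorem B, $Z_\nu$ is the product of the factors
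$$Z_O=\zeta(\mathrm{Ind}_J\beta(O),M_\Gamma)$$
over the $W_J$-orbits $O$ in $\Xi(\nu,J)$. Let $\mu$ be the $J$-dominant element of $O$.

Call $O$ **simplicial** if $J=J_1\sqcup J_2$, where $J_1$ is a component of type $A_{k-1}$, and $\alpha(\mu)=0$ for all $\alpha\in J$ except one end node of $J_1$. We allow $k=1$, in which case $J_1=\varnothing$ and $O=\{\nu\}$.

The alcove of $J_1$ is a simplex with $k$ vertices. Let $x\in\Omega_J$ correspond to the class of $\mu$ in $X/\mathbb ZR_J^\vee$. It acts on this simplex and commutes with $W_{J_2}$. For a face $A$ of the simplex, define:

- $D_A=W_A\times W_{J_2}$, where $W_A$ is the stabilizer of $A$ in $\mathbb ZR_{J_1}^\vee\rtimes W_{J_1}$;
- $n_A$, the least $n\ge1$ with $x^nA=A$;
- $\mathrm{sgn}_A$, the sign of the permutation that $x^{n_A}$ induces on the vertices of $A$.

Lemma 4 conjugates $(D_A,x^{n_A})$ to a geodesic type. Let $Z_A$ be its untwisted zeta function.

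**Proposition 7.** *If $O$ is simplicial, then*
$$Z_O(u)=\prod_{A\bmod x}Z_A\bigl(\mathrm{sgn}_A\,(q^{-\rho(\mu)}u)^{n_A}\bigr)^{(-1)^{\dim A}}.$$

*Proof.* For a finite-dimensional $H(J)$-module $\sigma$, form the cochain complex
$$\mathcal K^j(\sigma)=\bigoplus_{\dim A=j}\mathrm{Hom}_{H(J)_{D_A}}(\mathrm{triv},\sigma)\otimes\mathrm{or}(A).$$
Let $\mathrm{EP}(\sigma)$ be the alternating sum of the eigenvalues of $q^{-\rho(\mu-\nu)}T_x^J$ on its terms. By Lemma 4 and (2), it suffices to prove $\mathrm{EP}(\sigma)=\operatorname{div}(\beta(O),\sigma)$.

Only subsets $I\supset J_2$ contribute to $\beta(O)$. So both sides depend only on $\varepsilon_{J_2}\sigma$, as a module over the Hecke algebra of $(X^{W_{J_2}},R_{J_1})$. We pass to this algebra, and so assume $J_2=\varnothing$. The case $k=1$ is then clear.

Since $G$ is adjoint, the lattice surjects onto the coweight lattice of $A_{k-1}$. So the algebra is obtained from the affine Hecke algebra of $\mathrm{GL}_k$ by changing the lattice of central translations. By Zelevinsky's classification [Ze], its Grothendieck group of finite-dimensional modules is spanned by properly induced modules and by characters that are trivial on $H(J)^{\mathrm{aff}}$. We check these two cases.

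*Characters.* Let $\sigma$ be such a character, with weight $t$. The simplex is acyclic, so
$$\mathrm{EP}(\sigma)=[q^{-\rho(\mu-\nu)}\sigma(T^J_x)].$$
By inclusion–exclusion, $\operatorname{div}(\beta(O),\sigma)$ is the sum of $[t(\mu')]$ over those $\mu'\in O$ with all $c_\alpha\le0$. The only such element is the $J$-antidominant one, $\mu^-$. Finally,
$$t(\mu^-)=q^{\rho(\mu^--\nu)}\sigma(T^J_x),\qquad\rho(\mu^--\nu)=-\rho(\mu-\nu).$$

*Induced modules.* Let $\sigma$ be induced from a simple $H(Q)$-module with $Q\subsetneq J$. No element of $O$ lies in $\nu+\operatorname{span}R^\vee_Q$. So $\operatorname{div}(\beta(O),\sigma)=0$ by Lemma 6.

Twist the inducing module by $\xi\in\mathfrak a^{W_Q}\cap\operatorname{span}R_J^\vee$. Some power of $T_x^J$ acts by a scalar independent of $\xi$. By continuity, $\mathrm{EP}$ is independent of $\xi$. By Step 4 of Proposition 2, the complex $\mathcal K^\bullet(\sigma)$ computes $\mathrm{Ext}_{H(J)^{\mathrm{aff}}}(\mathrm{triv},\sigma)$. For generic $\xi$ this vanishes, because the central characters differ. So $\mathrm{EP}(\sigma)=0$. ∎

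*Proof of Theorem C.* In rank two, $\nu\ne0$ forces $|J|\le1$. So every orbit is simplicial.

For a classical group, the nonzero weights of the standard representation are the $e_i$ in type $A$, and the $\pm e_i$ otherwise. The slope $\nu$ is the average of $O$, and it must be dominant and nonzero. This leaves
$$O=\{e_1,\dots,e_k\},\qquad\nu=\tfrac1k(e_1+\dots+e_k),\qquad1\le k\le\operatorname{rank}G.$$
In type $D_n$ there is one further orbit, $\{e_1,\dots,e_{n-1},-e_n\}$. All these orbits are simplicial with $\mu=e_1$, and $x$ rotates the $k$ vertices cyclically. Proposition 7 now gives every $Z_\nu$ with $\nu\ne0$. ∎

This proves (5). The same formula holds in type $D_n$, with a second factor for $k=n$. It also holds in type $A_n$, where it has the shape of the Kang–Yu identity: the sets $A$ of size $j$ play the role of their $j$-geodesics.

### The group $G_2$

Let $V$ be the seven-dimensional representation, and let $a,b$ be the short and long simple coroots. The orbits of nonzero slope are
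$$\{2a+b\},\qquad\{a+b,\ a\},\qquad\{2a+b,\ a+b\}.$$
They have $\rho(\mu)=3,2,3$ respectively.

Let $Z_1$ and $Z_2$ be the untwisted zeta functions of lines through special vertices, with steps $2a+b$ and $3a+2b$. Let $Y_1$ and $Y_2$ be those of the strips of chambers in the same two directions. For these, a step is a glide reflection, of Coxeter length $3$ and $5$ respectively. Proposition 7 gives
$$L(\Gamma,V,q^3u)=Z_0(q^3u)\ \frac{Z_1(u)\,Z_1(q^2u^2)\,Z_2(u^2)}{Y_1(-qu)\,Y_2(-u)}.\tag{9}$$

In (4), only the weights $0$, $a$, $a+b$ and $2a+b$ contribute. Let $g_r$ be the sum of the three coefficients coming from the nonzero weights. Each of the three generating series is a constant term in one variable. Evaluating these by residues gives
$$\sum_{r\ge0}g_r(qw)^r=(1+q+q^2)\frac{1-qw}{1-w}+(1-q)\frac{1-qw^2}{1-w^2}\left[\frac{1-q^2w}{1-w/q^2}+\frac{(1+q)(1-q^2w^3)}{(1+w+w^2)(1-w/q)}\right].$$
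Partial fractions now give
$$Z_0(q^3u)^{-1}=\bigl[(1-u)(1-qu)\bigr]^{\chi}\,\Bigl[(1-q^2u)^{r_1}(1+q^2u)^{r_2}(1+q^2u+q^4u^2)^{r_3}(1-q^3u)\Bigr]^{N_\Gamma}.$$
Here $\chi=(q-1)(q^5-1)N_\Gamma$ is the Euler characteristic of the quotient, and
$$r_1=1-q^3-\frac{q(q-1)^2(q^2+5q+1)}6,\qquad r_2=\frac{q(q-1)(q^3-1)}2,\qquad r_3=\frac{q(q^2-1)^2}3 .$$

As a check, put $s=1+q+\dots+q^5$. Then $Z_i^{-1}$ has degree $sN_\Gamma$, and $Y_i^{-1}$ has degree $(1+q)sN_\Gamma$. The displayed $Z_0^{-1}$ has degree $(7-(3-2q)s)N_\Gamma$. So the reciprocals of both sides of (9) have degree $7N_\Gamma$.
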